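# Infinitely many sign-changing solutions of the Yamabe equation for generic metrics

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$. Put $s=n-2$, $p=1+4/s$ and $c_n=s/(4(n-1))$. We study the Yamabe equation
$$L_gu:=-\Delta_gu+c_nR_gu=f(u):=ns|u|^{p-1}u.\tag{Y}$$
On $\mathbb R^n$ it has the solution $U(y)=(1+|y|^2)^{-s/2}$. The metric has *positive type* if $L_g$ is positive definite.

**Previous results.** The existence of sign-changing solutions on a general manifold is "largely an open problem" [4].

- With symmetry or isoparametric structure there are multiplicity results. See Ding [6], del Pino–Musso–Pacard–Pistoia [5], Clapp–Fernández [3] and Fernández–Petean [7].
- Without symmetry, Ammann–Humbert [1] found one sign-changing solution when $g$ has positive type, is not locally conformally flat, and $n\ge11$. Clapp–Pistoia–Tavares [4] added $n=10$ under a curvature inequality.
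- For $3\le n\le10$, Premoselli–Vétois [14] showed that the minimization problem of [1] has no minimizer near the round sphere.

To my knowledge, infinitely many sign-changing solutions were not known for generic metrics in any dimension. For $4\le n\le9$ and positive type, even one was not known.

**Theorem 1.** *Let $n\ge4$. For a $C^\infty$-open and dense subset of the metrics of positive type on $M$, equation (Y) has sign-changing solutions $u_k$ with $\int|u_k|^{p+1}\to\infty$. If $n\ge7$, the same holds for an open and dense subset of all metrics with $\ker L_g=0$.*

The condition $\ker L_g=0$ is itself generic [9]. Theorem 1 follows from an explicit criterion. Let $W_g$ be the Weyl tensor. A closed geodesic is *nondegenerate* if it has no nonzero periodic normal Jacobi field.

**Theorem 2.** *Assume one of the following.*

*(A) $4\le n\le9$, and (Y) has a solution $u_0>0$ with $L_g-f'(u_0)$ invertible. Put $\hat g=u_0^{4/s}g$.*

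*(B) $n\ge7$, $\ker L_g=0$, and $W_g$ vanishes nowhere. Put $\hat g=|W_g|_g\,g$.*

*Let $\gamma$ be an embedded nondegenerate closed geodesic of $\hat g$. Then for every large even $k$, (Y) has a sign-changing solution $u_k\in C^2(M)$. The measures $k^{-1}|u_k|^{p+1}dV_g$ converge weakly to $\int_{\mathbb R^n}U^{p+1}$ times normalized $\hat g$-arclength on $\gamma$.*

Dimension three and the remaining nongeneric metrics are not settled here.

**The idea.** Guo and Xuanyuan [11] crown a nondegenerate radial solution of a Hamiltonian system with a ring of $k$ bubbles of the opposite sign, using $k$ as the only large parameter. This device goes back to [16, 5, 10]. In the scalar case, the radius of their ring maximizes $r^{s/2}u_0(r)$. This says that the ring is a closed geodesic of $u_0^{4/s}dx^2$, a condition that makes sense on any manifold and leads to (A). In (B) the bubbles alternate in sign, and the Weyl curvature replaces $u_0$.

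Without symmetry, the reduced problem has $k(n+1)$ variables instead of two. We write its gradient in discrete divergence form and prove that its linear part is hyperbolic in a maximum norm, uniformly in $k$. Relative errors of size $o(1)$ are then harmless.

## 2. The approximate solution

By conformal invariance, assume $g=\hat g$. Thus $u_0=1$ in (A) and $|W|=1$ in (B). Let $\ell$ be the length of $\gamma$ and put $\varepsilon=\ell/k$. Fix a radial cutoff $0\le\chi\le1$, equal to $1$ on $B_{1/2}$ and supported in $B_1$.

### Configurations

A parallel normal frame gives Fermi coordinates $(t,w)\in\mathbb R\times\mathbb R^{n-1}$ near $\gamma$. Here $(t,w)\sim(t+\ell,\mathcal Ow)$ for an orthogonal matrix $\mathcal O$, and
$$g_{ab}=\delta_{ab}+O(|w|^2),\qquad g_{tt}=1-\mathcal R(t)w\cdot w+O(|w|^3).\tag{1}$$
The Jacobi equation is $w''+\mathcal Rw=0$.

Let $E$ be the space of sequences $z=(b_i,e_i,w_i)_{i\in\mathbb Z}$ such that $b,e$ are real and $k$-periodic, $\sum_1^ke_i=0$, and $w_{i+k}=\mathcal Ow_i$. Put $\partial w_i=(w_{i+1}-w_i)/\varepsilon$. Let $\|z\|$ be the maximum, and $\|z\|_1$ the sum, of the numbers
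$$|b_i|,\ |e_i|,\ |w_i|,\ |\partial w_i|\qquad(1\le i\le k).$$
The sum of their squares defines an inner product on $E$.

Let $\xi$ be the periodic sequence of mean zero with $\xi_{i+1}-\xi_i=e_i$. For $\theta\in\mathbb R$ define
$$t_i=\theta+\varepsilon(i+\xi_i),\qquad x_i=(t_i,w_i),\qquad X_i=x_i/\varepsilon .$$
Then $X_{i+1}-X_i=(1+e_i,\partial w_i)$, and $(\theta,z)$ are local coordinates for $(b_i,x_i)_{i=1}^k$.

We assume $\|z\|\le\eta_0$, a small fixed constant. All constants, and all $o(1)$ terms as $k\to\infty$, are uniform in $i,\theta,z$.

### Scales

Put $Z=\sum_{j\ge1}m_jj^{-s}>0$ and $\mathsf c=s|S^{n-1}|$. In (B) put $C_n=\frac{c_n}{6n}\int|y|^2U^2$. The remaining data are:

| | $\sigma_i$ | $m_j$ | $\beta$ | $v_0$ | definition of $\lambda$ |
|---|---|---|---|---|---|
| (A) | $1$ | $1$ | $1$ | $-2Z$ | $\lambda=(2Z)^{-2/s}\varepsilon$ |
| (B) | $(-1)^i$ | $(-1)^{j-1}$ | $8/s$ | $0$ | $C_n\varepsilon^4\lambda^{4-s}=s\mathsf cZ$ |

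In both cases
$$\lambda\to0,\qquad \lambda\ge c\varepsilon^4,\qquad \varepsilon^4\lambda^{4-s}\le C.\tag{2}$$

Unless stated otherwise, we now use the metric $\bar g=\varepsilon^{-2}g$ and write $L=L_{\bar g}$. With $u=(\lambda/\varepsilon)^{s/2}v$, equation (Y) becomes
$$\mathsf E(v):=Lv-\lambda^2f(v)=0.$$
The constant $v_0$ is a solution.

### Bubbles

We use conformal normal coordinates [12, Theorem 5.1]. For each $x$ there is $\Lambda_x>0$, with $\Lambda_x(x)=1$ and $d\Lambda_x(x)=0$, such that in normal coordinates of $g_x=\Lambda_x^{4/s}g$ at $x$,
$$\det g_x=1+O(|y|^{n+1}),\qquad R_{g_x}=q_x(y)+O(|y|^3),\qquad \Delta q_x=-\tfrac16|W(x)|_g^2.\tag{3}$$
Here $q_x$ is a quadratic form. The construction obtains finitely many Taylor coefficients of $\log\Lambda_x$ algebraically from the curvature and its derivatives, so it is smooth in $x$.

Write $\Lambda_i=\Lambda_{x_i}$. Near $x_i$, let $y$ denote normal coordinates of $\Lambda_i^{4/s}\bar g$. With $\mu_i^{s/2}=e^{b_i}$ and a small fixed $r_0$, set
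$$B_i=\mu_i^{s/2}(\lambda^2\mu_i^2+|y|^2)^{-s/2},\qquad V_i=\chi(\varepsilon y/r_0)\Lambda_iB_i.$$
Let $V$ be $v_0+\sum_j\sigma_jV_j$, modified near each $x_i$ by subtracting $\chi(y/4\lambda)(v_0+\sum_{j\ne i}\sigma_jV_j)$. Thus $V=\sigma_iV_i$ on the *core* $|y|\le2\lambda$.

Let $\rho_j=\operatorname{dist}(\cdot,x_j)$ and $r=\lambda+\min_j\rho_j\le C/\varepsilon$. Since $\gamma$ is embedded, $\operatorname{dist}(x_i,x_j)$ is comparable to the cyclic distance from $i$ to $j$. Hence
$$\sum_{j=1}^k\rho_j^{-a-1}\simeq r^{-a}\qquad(r\ge1,\ a>0).\tag{4}$$
Put $\alpha=1/20$ and $\tau=s-5/4$, and define
$$\omega=\begin{cases}\lambda^\alpha r^{-\alpha},&r\le1,\\ \lambda^\alpha r^{-\tau},&r\ge1,\end{cases}\qquad \|\phi\|_*=\sup|\phi|/\omega .$$

**Lemma 3.**

*(a) $\|(L-\lambda^2f'(v_0))^{-1}h\|_*\le C\|r^2h\|_*$.*

*(b) $\|r^2\mathsf E(V)\|_*\le C$.*

*(c) For fixed $\Theta$, uniformly on $M$ and for $\|\psi\|_*\le\Theta$,*
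$$r^2\lambda^2|f'(V+\psi)-f'(v_0)|\le C_\Theta(\lambda/r)^2+o(1),\qquad r^2\lambda^2|f'(V+\psi)-f'(V)|=o(1).$$

*Proof.* (a) The operator is $\varepsilon^2$ times a fixed invertible operator, so its Green function is bounded by $C\operatorname{dist}^{-s}$. By (4),
$$r^{-2}\omega\le C\lambda^\alpha\sum_j\big[1_{\{\rho_j\le1\}}(\lambda+\rho_j)^{-2-\alpha}+(1+\rho_j)^{-\tau-3}\big].$$
Since $2<\tau+3<n$, the integral of the $j$th bracket against $\operatorname{dist}^{-s}$ is at most
$$C(\lambda+\rho_j)^{-\alpha}(1+\rho_j)^{\alpha-s}+C(1+\rho_j)^{-\tau-1}.$$
Summing with (4) gives (a).

(b) Since $B_j$ is radial and $-\Delta B_j=\lambda^2f(B_j)$ in $\mathbb R^n$, (3) gives
$$|\mathsf E(V_j)|\le C\varepsilon^4(\lambda+\rho_j)^{2-s},$$
including in the cutoff region. For $\rho_j\le1$ this is at most $C\lambda^\alpha(\lambda+\rho_j)^{-2-\alpha}$, by (2). For $\rho_j\ge1$ it is at most $C\varepsilon^{1/4}\rho_j^{-\tau-3}$, and $\varepsilon^{1/4}\le C\lambda^\alpha$. So these terms sum to $O(r^{-2}\omega)$. The modification of $V$ contributes $O(\lambda^{-2})$ on $\{r\le C\lambda\}$.

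It remains to bound $\lambda^2|f(V)-f(v_0)-\sum\sigma_jf(V_j)|$. For $r\le1$ it is $O(\lambda^2r^{-4})$. For $r\ge1$ we have $\sum V_j\le Cr^{1-s}$, so it is $O(\varepsilon^2r^{1-s})$ in (A) and $O(\lambda^2r^{-p(s-1)})$ in (B). Each bound is $O(r^{-2}\omega)$.

(c) For $r\le1$, use $|V+\psi|\le C_\Theta r^{-s}$. For $r\ge1$, use $|V+\psi-v_0|\le C_\Theta r^{-\tau}$. There the first expression is $O(\varepsilon^2r^{2-\tau})=o(1)$ in (A), and $O(\lambda^2r^{2-4\tau/s})=o(1)$ in (B).

This also bounds the second expression by $C_\Theta R^{-2}+o(1)$ on $\{r\ge R\lambda\}$. On $\{r\le R\lambda\}$ it is at most $R^2|f'(\lambda^sV+\lambda^s\psi)-f'(\lambda^sV)|=o(1)$. Let $R\to\infty$. ∎

## 3. Reduction to finite dimensions

Let $U_0=y\cdot\nabla U+\frac s2U$ and $U_l=\partial_lU$ for $1\le l\le n$. These span the finite-energy kernel of $-\Delta-f'(U)$ [2]. A kernel element that decays like a negative power has finite energy, by iteration of Green's formula.

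Put $K_l=\chi U_l$. The matrix $(\int K_lU_m)$ is diagonal and positive. Define $\mathcal S_i$ and $K_{il}$ by
$$\mathcal S_i\phi(y)=\mu_i^{s/2}(\phi/\Lambda_i)(\lambda\mu_iy),\qquad \int_MK_{il}\phi=\lambda^s\int_{\mathbb R^n}K_l\,\mathcal S_i\phi\,dy.$$
The function $K_{il}$ is $O(\lambda^{-2})$ and supported in the $i$th core. The span of $K_{i0},\dots,K_{in}$ does not depend on the frame at $x_i$.

**Proposition 4.** *For large $k$ there is $v=V+\phi$, depending $C^1$ on $(\theta,z)$, such that $|\phi|+r|\nabla\phi|\le C\omega$ and, for some constants $c_{il}$,*
$$\mathsf E(v)=\sum c_{il}K_{il},\qquad \int K_{il}v=\sigma_i\int K_lU.\tag{5}$$

*Proof.* The constraints say that $\int K_{il}\phi=0$. Consider first the linear problem
$$L\phi-\lambda^2f'(V)\phi=h+\sum c_{il}K_{il},\qquad \int K_{il}\phi=0.$$
We claim that $\|\phi\|_*+\max|c_{il}|\le C\|r^2h\|_*$. If not, there is a sequence $k\to\infty$ along which the left side equals $1$ and $\|r^2h\|_*\to0$.

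Choose any indices $i=i(k)$. Along a subsequence, $c_{il}\to c_l$ and $\mathcal S_i\phi\to\phi_\infty$ locally, where
$$-\Delta\phi_\infty-f'(U)\phi_\infty=\sum c_lK_l,\qquad|\phi_\infty|\le C(1+|y|)^{-\alpha},\qquad\int K_l\phi_\infty=0.$$
Testing with $\chi(y/R)U_m$ and letting $R\to\infty$ gives $c_m=0$. The constraints then give $\phi_\infty=0$.

Hence $\max|c_{il}|\to0$, and $\phi\to0$ uniformly on $\{r\le R\lambda\}$ for each $R$. By Lemma 3(c), $\|r^2\lambda^2(f'(V)-f'(v_0))\phi\|_*\to0$. Lemma 3(a) now gives $\|\phi\|_*\to0$, a contradiction.

The linear problem is Fredholm of index zero in $W^{2,2n}$, so it is uniquely solvable. By Lemma 3(b,c), the contraction principle solves (5) in a ball $\|\phi\|_*\le\Theta$, with $\Theta$ large and fixed. Elliptic estimates on balls of radius $cr$ give the gradient bound. The implicit function theorem gives the $C^1$ dependence. ∎

By elliptic regularity $v\in C^2$. We record two consequences:
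$$v/\Lambda_i=\sigma_iB_i+\psi_i,\qquad|\psi_i|+r|\nabla\psi_i|\le C\qquad(|y|\le1/4),\tag{6}$$
$$|v-v_0|+r|\nabla v|\le Cr^{-\tau}\qquad(r\ge1/10).\tag{7}$$

We also need local limits. Given any sequence of configurations with $k\to\infty$, centre the indices at $i$ and the coordinates $X=(t,w)/\varepsilon$ at $X_i$. Along a subsequence, the parameters converge and $\bar g$ converges to a constant metric. Away from the poles,
$$v\longrightarrow v_\infty=v_0+\sum_{j\in\mathbb Z}a_j|X-X_j|^{-s}\quad\text{in }C^1_{\rm loc},\qquad a_j=\sigma_je^{b_j}.\tag{8}$$
Indeed, $\omega\to0$ there and the tails are uniformly summable.

The norm in (8) is that of the limit metric. By (1), replacing it with the Euclidean norm causes errors $O(\|z\|^2)$. We write $\approx$ for equality up to $O(\|z\|^2)+o(1)$. It suffices to verify such an equality along these subsequences.

## 4. The gradient of the reduced energy

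Let $\hat f(v)=\int_0^vf$. For the function $v$ of Proposition 4, define
$$F(\theta,z)=\int_M\mathcal L(\bar g,v),\qquad \mathcal L(\mathsf g,v)=\tfrac12|\nabla v|_{\mathsf g}^2+\tfrac12c_nR_{\mathsf g}v^2-\lambda^2\hat f(v).$$
Put $\Phi=-F/\mathsf c$ in (A) and $\Phi=F/\mathsf c$ in (B). The model energy is
$$\Phi_0(z)=\sum_{i=1}^k\Big[\sum_{j\ge1}\frac{m_je^{b_i+b_{i+j}}}{|X_{i+j}-X_i|^s}-\frac{2Z}\beta e^{\beta b_i}\Big].$$
Write $\mathcal R_i=\mathcal R(\theta+i\varepsilon)$.

**Proposition 5.** *At a critical point of $\Phi$ we have $\mathsf E(v)=0$. Moreover, for all $\dot z\in E$,*
$$\Big|\partial_z\Phi[\dot z]-d\Phi_0[\dot z]-sZ\sum_{i=1}^k\mathcal R_iw_i\cdot\dot w_i\Big|\le(C\|z\|^2+o(1))\|\dot z\|_1.\tag{9}$$

*Proof.* **Step 1: an exact formula.** We vary the parameters of the $i$th bubble only. A *dilation* varies $\log\mu_i$ at unit speed. A *translation* moves $x_i$ with unit velocity $\zeta$ and transports its frame in parallel.

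Put $\tilde v=v/\Lambda_i$ and $\mathsf g=\Lambda_i^{4/s}\bar g$. Then $\dot{\mathcal S}_i=\mathcal S_iD$, where $Dv=\Lambda_i(Y\tilde v+\varphi\tilde v)$, with the following $Y$ and $\varphi$.

- For a dilation, $Y=y\cdot\nabla$ and $\varphi=s/2$.
- For a translation, $Y=Y_{x_i,\zeta}$ is the velocity field of the moving chart, and $\varphi=-(\log\Lambda_{x_i})^{\textstyle\cdot}$.

Differentiating the constraints in (5) gives $\int K_{jl}\dot v=-\delta_{ij}\int K_{il}Dv$. With $\kappa=\chi(4y)$ we obtain
$$\dot F=-\sum_lc_{il}\int K_{il}Dv=-\int\kappa\,\mathsf E(v)Dv.\tag{10}$$
By (6), $\lambda^s\mathcal S_iDv\to\sigma_iU_0$ on $B_1$ for the dilation. Likewise $\lambda^{s+1}\mu_i\mathcal S_iDv\to\sigma_iU_m$ for the $m$th coordinate translation. So $dF=0$ forces every $c_{il}$ to vanish. This proves the first assertion.

Let $\dot{\mathsf g}=\operatorname{Lie}_Y\mathsf g-\frac4s\varphi\mathsf g$. Diffeomorphism invariance and conformal covariance turn (10) into the Pohozaev identity
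$$\dot F=I-\int\big\langle\nabla\kappa,\ (Y\tilde v+\varphi\tilde v)\nabla\tilde v-\mathcal L(\mathsf g,\tilde v)Y-\tfrac12\tilde v^2\nabla\varphi\big\rangle_{\mathsf g}\,dV_{\mathsf g},\tag{11}$$
where
$$I=\int\kappa\,\partial_{\mathsf g}\big(\mathcal L(\mathsf g,\tilde v)\sqrt{\det\mathsf g}\big)[\dot{\mathsf g}]\,dy.$$
To see this, vary $(\mathsf g,\tilde v)$ by $(\dot{\mathsf g},Y\tilde v+\varphi\tilde v)$. The density $\mathcal L\,dV$ changes by $\operatorname{div}(\mathcal LY+\frac12\tilde v^2\nabla\varphi)\,dV$. Multiply by $\kappa$ and integrate by parts.

**Step 2: the interior term.** For a dilation, $\dot{\mathsf g}_{ab}=y\cdot\nabla\mathsf g_{ab}$. For a translation, $\dot{\mathsf g}_{ab}$ is the derivative of the metric coefficients with respect to the centre of the chart. Put $\iota=1$ in the first case and $\iota=\varepsilon$ in the second. The Gauss lemma and (3) give
$$(\mathsf g^{ab})^{\textstyle\cdot}y_b=0,\qquad(\mathsf g^{ab})^{\textstyle\cdot}=O(\iota\varepsilon^2|y|^2),\qquad(\det\mathsf g)^{\textstyle\cdot}=O(\iota|\varepsilon y|^{n+1}),$$
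$$\dot R=\iota\varepsilon^4\dot q(y)+O(\iota\varepsilon^5|y|^3).$$
Here $\dot q=4q_{x_i}$ for a dilation. For a translation, $\dot q$ is a derivative of $q_x$ with respect to $x$.

By the first identity, the radial part of $\tilde v$ drops out of $(\mathsf g^{ab})^{\textstyle\cdot}\partial_a\tilde v\,\partial_b\tilde v$. Also $|\mathcal L|\le Cr^{2-2n}$. Thus (6) yields
$$I=\frac{c_n}2\int\kappa\dot RB_i^2\,dy+O(\iota\varepsilon^2).$$

In (A) we have $s\le7$, so $\varepsilon^4\int\kappa|y|^2B_i^2\le C\varepsilon^4\lambda^{-3}=o(1)$. Hence $I=o(\iota)$.

In (B),
$$\int\kappa|y|^2B_i^2=(1+o(1))\lambda^{4-s}\mu_i^4\int|y|^2U^2,$$
and $\Delta q_x=-1/6$ for every $x$. For a translation, $\dot q$ therefore has spherical mean zero, and $I=O(\varepsilon^2)$. For a dilation its spherical mean is $-|y|^2/(3n)$. The choice of $\lambda$ then gives $I=-s\mathsf cZe^{\beta b_i}+o(1)$.

**Step 3: dilations.** Write $v_\infty=a_i|X-X_i|^{-s}+H_i$, with $H_i$ harmonic near $X_i$. By (8), the last term of (11), with its sign, converges to the outward flux around the pole of the divergence-free field
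$$(y\cdot\nabla v_\infty+\tfrac s2v_\infty)\nabla v_\infty-\tfrac12|\nabla v_\infty|^2y.$$
Evaluating on shrinking spheres gives $-\frac s2\mathsf c\,a_iH_i(X_i)$. Since $b_i=\frac s2\log\mu_i$, in both cases
$$\partial_{b_i}\Phi\approx\sum_{j\ne i}\frac{m_{|i-j|}e^{b_i+b_j}}{|X_j-X_i|^s}-2Ze^{\beta b_i}=\partial_{b_i}\Phi_0.\tag{12}$$

**Step 4: translations in divergence form.** Define
$$\mathcal G(x,v)=\tfrac12c_nR_{\bar g}(v^2-v_0^2)-\lambda^2(\hat f(v)-\hat f(v_0)),\qquad \mathbf T=dv\otimes dv-(\tfrac12|\nabla v|^2+\mathcal G)\bar g.$$
Outside the cores, $\operatorname{div}\mathbf T=-d_x\mathcal G$. In (A), $\mathcal G$ is independent of $x$ and vanishes to second order at $v_0$. In both cases (7) gives
$$|\mathbf T|\le Cr^{-2\tau-2},\qquad|d_x\mathcal G|\le C\varepsilon^2r^{-2\tau-1}\qquad(r\ge1/10).\tag{13}$$
On the support of $\nabla\kappa$, both $\Lambda_i-1$ and $\varphi$ are $O(\varepsilon^2)$ in $C^1$. So (11) and Step 2 give
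$$\dot F=-\int\mathbf T(\nabla\kappa,Y)+o(\varepsilon).$$

We now replace the ball by a slab. Let $h_i=h((t-t_i)/\varepsilon)$, where $h$ is smooth, $h=0$ on $(-\infty,2/5]$, and $h=1$ on $[3/5,\infty)$. Let $\chi_\perp=\chi(w/r_1)$ with $r_1\ll r_0$ fixed, and put $\chi_i=(h_{i-1}-h_i)\chi_\perp$.

On the support $\Sigma$ of $\chi_i-\kappa$ we have $r\ge1/10$ and $r\simeq\rho_i$. The part of $\Sigma$ where $r\le R$ has volume $O(R^{n-1})$. Therefore
$$\int_\Sigma r^{-2\tau-2}\le C,\qquad \int_\Sigma\varepsilon^2r^{-2\tau-1}\le C\varepsilon^{3/2}.\tag{14}$$

Because the frame moves in parallel, $Y_{x,\zeta}(x)=\zeta$ and $\nabla Y_{x,\zeta}(x)=0$. Consequently, if $\zeta$ is transported in parallel as $x$ moves, the derivative of the field $Y_{x,\zeta}$ also vanishes at the point $x$. These fields are smooth at the scale of $g$. Taylor's formula thus gives, on $\Sigma$,
$$|\nabla Y_{x_i,\zeta}|+|Y_{x_i,\zeta}-Y_{x_{i-1},P\zeta}|\le C\varepsilon^2r,$$
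where $P$ is parallel transport along the short geodesic to the preceding point. Also $|\nabla\chi_\perp|\le C\varepsilon^2r$, since $r\simeq1/\varepsilon$ wherever $\nabla\chi_\perp\ne0$.

Integrate the divergence of $(\chi_i-\kappa)\mathbf T(\cdot,Y)$ and use (13) and (14). The result is
$$\dot F=\langle T_i,\zeta\rangle-\langle T_{i-1},P\zeta\rangle+o(\varepsilon),\qquad \langle T_i,\zeta\rangle:=\int\chi_\perp\mathbf T(\nabla h_i,Y_{x_i,\zeta}).\tag{15}$$

**Step 5: the fluxes.** By (8), (13) and dominated convergence, $T_i$ tends to the flux of the flat stress tensor of $v_\infty$ through a hyperplane between $X_i$ and $X_{i+1}$.

Suppose first that there are finitely many poles. By the divergence theorem, this flux is the sum over $j\le i$ of the fluxes through small spheres around $X_j$. These equal $-\mathsf c\,a_j\nabla H_j(X_j)$, and the contributions of pairs on the same side cancel.

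We may pass to infinitely many poles. The gradients of the partial sums are $O(r^{-s})$ on the hyperplane, and $\sum_{j\le i<l}(l-j)^{-s-1}<\infty$. Thus
$$T_i\approx-s\mathsf c\sum_{j\le i<l}a_ja_l\frac{X_l-X_j}{|X_l-X_j|^n}.$$

Now move all the points, with velocities $\zeta_i$. Summing (15) gives
$$\dot\Phi=\sum_{i=1}^k\langle\mathsf T_i,P\zeta_{i+1}-\zeta_i\rangle+o(\varepsilon)\sum_{i=1}^k|\zeta_i|,\tag{16}$$
where
$$\mathsf T_i\approx\mathsf T_i^0:=-s\sum_{j\le i<l}m_{l-j}e^{b_j+b_l}\frac{X_l-X_j}{|X_l-X_j|^n}=(-sZ,0)+O(\|z\|).$$
Direct differentiation gives $\dot\Phi_0=\sum\mathsf T_i^0\cdot(\zeta_{i+1}-\zeta_i)$.

**Step 6: the curvature term.** At fixed $\theta$, we have $\zeta_i=(\dot\xi_i,\dot w_i/\varepsilon)$ in the coordinates $X$. Hence
$$\sum\big(|\zeta_{i+1}-\zeta_i|+\varepsilon|\zeta_i|\big)\le C\|\dot z\|_1.$$
Let $\Gamma$ denote the Christoffel symbols of $g$ in Fermi coordinates. Then
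$$P\zeta_{i+1}=\zeta_{i+1}+\varepsilon\Gamma_{x_i}(X_{i+1}-X_i,\zeta_{i+1})+O(\varepsilon^2|\zeta_{i+1}|).$$
By (1), $\Gamma=O(|w|)$, and the $t$-component of $\Gamma(\partial_t,\zeta)$ is $-\mathcal Rw\cdot\zeta^\perp+O(|w|^2|\zeta|)$. Finally, $\mathcal R(t_i)=\mathcal R_i+O(\|z\|)$. Substituting these facts into (16) and adding (12) proves (9). ∎

## 5. Uniform hyperbolicity

For a sequence $e$, write $[e]_{ij}=j^{-1}(e_i+\dots+e_{i+j-1})$. The definition of $Z$ and the condition $\sum e_i=0$ give $d\Phi_0(0)=0$. Adding the curvature term to the Hessian of $\Phi_0$ at $0$ gives the quadratic form
$$Q_\theta(z)=\sum_{i=1}^k\Big\{\sum_{j\ge1}\frac{m_j}{j^s}\Big[(b_i+b_{i+j}-s[e]_{ij})^2+s[e]_{ij}^2-s|[\partial w]_{ij}|^2\Big]-2Z\beta b_i^2+sZ\,\mathcal R_iw_i\cdot w_i\Big\}.$$
Let $\mathcal A_\theta$ be the self-adjoint operator on $E$ that represents $Q_\theta$.

**Proposition 6.** *For large $k$ and all real $\theta,\varsigma$, in the maximum norm,*
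$$\|\nabla_z\Phi-\mathcal A_\theta z\|\le C\|z\|^2+o(1),\qquad\|\mathcal A_\theta\|\le C,\qquad\|(\mathcal A_\theta-\mathrm i\varsigma)^{-1}\|\le C.$$

*Proof.* **Duality.** We claim that if $|\langle z,\dot z\rangle|\le\|\dot z\|_1$ for all $\dot z$, then $\|z\|\le C$. This is clear for $b$ and $e$.

For $w$, the Hahn–Banach theorem gives $\partial^*(\partial w-h)=h'-w$ for some sequences with $|h_i|,|h_i'|\le1$. Testing with $w$ bounds the averages of $|w_i|^2$ and $|\partial w_i|^2$, so $w$ is bounded. Then $\partial w-h$ has increments $O(\varepsilon)$ and bounded mean square, so it too is bounded. This proves the claim.

Averaging is a contraction on $\ell^1$ and $\ell^\infty$, and $\sum j^{-s}<\infty$. Hence the second and third derivatives of $\Phi_0$ are uniformly bounded when one argument is measured by $\|\cdot\|_1$ and the others by $\|\cdot\|$. With (9) and the claim, this proves the first two estimates.

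For large $|\varsigma|$, the third estimate follows from a Neumann series. So assume $\varsigma$ is bounded. The operator splits into a $(b,e)$ block and a $w$ block.

**The $(b,e)$ block.** This is convolution with a fixed matrix kernel in $\ell^1(\mathbb Z)$, followed by removal of the mean of $e$. Put
$$\mathsf u_j=\cos(j\vartheta/2),\qquad \mathsf d_j=\frac{\sin(j\vartheta/2)}{j\sin(\vartheta/2)}.$$
The symbol of the convolution is unitarily conjugate to the matrix $\mathsf H(\vartheta)$ of the form
$$\sum_{j\ge1}m_jj^{-s}\big[(2\mathsf u_jb-s\mathsf d_je)^2+s\mathsf d_j^2e^2\big]-2Z\beta b^2.\tag{17}$$
Since $\mathsf d_1=1$, $|\mathsf d_j|\le1$ and $\sum_{j\ge2}j^{-s}<1$, we have $\mathsf H_{ee}>0$. We show that $\det\mathsf H<0$. By evenness, it suffices to take $0\le\vartheta\le\pi$.

In (A), $\det\mathsf H(0)=2s(1-s)Z^2<0$. For $\vartheta>0$, set $G(\vartheta)=\sum j^{-n}(1-\cos j\vartheta)$. Then
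$$\sin^2(\vartheta/2)\det\mathsf H=s\big[(s+1)GG''-s(G')^2\big].$$
This expression also occurs in Musso and Wei's study of the Euclidean crown [13]. On $(0,\pi)$,
$$-G'''=\sum_{j\ge1}\frac{\sin j\vartheta}{j^{s-1}}=\frac1{(s-2)!}\int_0^\infty\frac{x^{s-2}\sin\vartheta}{2(\cosh x-\cos\vartheta)}\,dx>0.$$
The function $2GG''-(G')^2$ vanishes at $0$ and has derivative $2GG'''<0$. So it is negative on $(0,\pi]$. As $(s+1)/2\le s$, we get $\det\mathsf H<0$.

In (B), we have $s\ge5$. Evaluate (17) at $b=1$, $e=2\mathsf u_1/(s+1)$. The first bracket equals $4\mathsf u_1^2/(s+1)$. Every bracket is at most $17$, and the term $j=2$ is nonpositive. Since $Z\ge1-2^{-s}$, the value is at most
$$\frac4{s+1}+\frac{17\cdot2^{1-s}}{s-1}-\frac{16Z}s\le\frac{4+2-15}s<0.$$
Thus $\mathsf H$ is indefinite, and again $\det\mathsf H<0$.

It follows that $\mathsf H(\vartheta)-\mathrm i\varsigma$ is always invertible. By Wiener's lemma, the inverse convolution has an $\ell^1$ kernel, continuous in $\varsigma$. This bounds the resolvent on pairs $(b,e)$ of mean zero. On the complementary line of constant $b$, the operator is multiplication by $Z(4-2\beta)>0$.

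**The $w$ block.** Let $\mathcal M$ be the convolution with symbol $\mathsf H_{ee}/(s(s+1)Z)$. This symbol is positive and equals $1$ at $0$. Divide the block by $-sZ$.

If the resolvent bound fails, there are sequences with $k\to\infty$, $\|w\|=1$ and $\|h\|\to0$ such that
$$\mathsf p:=(\mathcal M-\mathrm i\varsigma)\partial w-\partial h\qquad\text{satisfies}\qquad(\partial^*\mathsf p)_i=(\mathcal R_i+\mathrm i\varsigma)w_i+h_i.$$
By periodicity we may assume that $\theta$ converges, and likewise $\varsigma$.

Both $w$ and $\mathsf p$ are bounded and have increments $O(\varepsilon)$. Their linear interpolants at the nodes $\theta+i\varepsilon$ therefore converge uniformly along a subsequence. By Wiener's lemma, the kernels of $(\mathcal M-\mathrm i\varsigma)^{-1}$ converge in $\ell^1$, and their sums are $(1-\mathrm i\varsigma)^{-1}$. Hence
$$\partial w=(1-\mathrm i\varsigma)^{-1}\mathsf p+o(1)\quad\text{uniformly}.$$
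So $\partial w$ also converges uniformly, and the limit $w$ is nonzero. It satisfies
$$-w''-\mathcal Rw=\mathrm i\varsigma(w-w''),\qquad w(t+\ell)=\mathcal Ow(t).$$
Pairing with $\bar w$ and taking imaginary parts gives $\varsigma=0$. Then $w$ is a nonzero periodic Jacobi field, a contradiction. ∎

## 6. Proof of Theorem 2

We use Ważewski's retract argument. Choose $\eta=\eta_k\to0$ so slowly that
$$\|\nabla_z\Phi-\mathcal A_\theta z\|=o(\eta)\qquad\text{for }\|z\|\le\eta.$$

Let $\Pi_\theta^\pm$ be the positive and negative spectral projections of $\mathcal A_\theta$. By Proposition 6, the resolvent is uniformly bounded on a fixed strip around the imaginary axis and outside a fixed disc. Cauchy's formula gives $\|e^{\mp t\mathcal A_\theta}\Pi_\theta^\pm\|\le Ce^{-ct}$ for $t\ge0$. Therefore the seminorms
$$N_\pm(\theta,z)=\int_0^\infty\|e^{\mp t\mathcal A_\theta}\Pi_\theta^\pm z\|\,dt$$
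are uniformly comparable to $\|\Pi_\theta^\pm z\|$. For fixed $k$ they are locally Lipschitz in $(\theta,z)$.

Fix $c_1>0$, independent of $k$, such that
$$\mathcal B=\{N_+\le c_1\eta,\ N_-\le c_1\eta\}\subset\{\|z\|\le\eta/2\}.$$
All these objects are invariant under $(\theta,b,e,w)\mapsto(\theta+\ell,b,e,\mathcal Ow)$, and the quotient of $\mathcal B$ is compact.

Suppose that $\Phi$ has no critical point in $\mathcal B$. Take $\delta>0$ small, depending on $k$, and approximate the field $(-\delta\,\partial_\theta\Phi,-\nabla_z\Phi)$ closely by a smooth invariant field. Along its flow in $\mathcal B$, the function $\Phi$ decreases at a rate bounded away from zero. Moreover, for almost every time,
$$\dot N_+\le-\|\Pi_\theta^+z\|+o(\eta),\qquad\dot N_-\ge\|\Pi_\theta^-z\|-o(\eta).$$
So every orbit leaves $\mathcal B$. It does so through $\{N_-=c_1\eta\}$, near which $N_-$ strictly increases. The exit point thus depends continuously on the initial point.

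Consider the disc
$$\mathcal D=\{\theta=0,\ z\in\operatorname{ran}\Pi_0^-,\ N_-\le c_1\eta\}.$$
Send each point of $\mathcal D$ to the value of $\Pi_\theta^-z$ at its exit point. The bundle $\operatorname{ran}\Pi_\theta^-$ over $\mathbb R$ is trivial. We obtain a continuous map $\mathcal D\to\operatorname{ran}\Pi_0^-\setminus\{0\}$ that is the identity on $\partial\mathcal D$. This contradicts Brouwer's theorem.

Hence $\Phi$ has a critical point with $\|z\|\le\eta_k$. By Proposition 5, $u_k=(\lambda/\varepsilon)^{s/2}v$ solves (Y). In (A) it is positive in the cores and, by (7), negative far from $\gamma$. In (B) it has opposite signs in consecutive cores.

Finally, $|u_k|^{p+1}dV_g=\lambda^n|v|^{p+1}dV_{\bar g}$. By (6), each ball $|y|\le1/4$ carries mass $\int U^{p+1}+o(1)$. By (7), the rest of $M$ carries mass $O(1)$ in (A) and $O(k\lambda^n)$ in (B). Since $\|z\|\to0$, the points $x_i$ equidistribute along $\gamma$. ∎

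## 7. Proof of Theorem 1

We use (A) for $n\le6$ and (B) for $n\ge7$. Work in the separable Hilbert manifold of $H^m$ metrics, with $m$ large. By the implicit function theorem, the hypotheses of Theorem 2, including the existence of $\gamma$, define an open set. It suffices to prove that this set is dense in the relevant class of metrics for every large $m$. Smooth approximation then gives $C^\infty$ density.

We use the Sard–Smale theorem [15] in the following form. Consider a $C^1$ equation depending on $g$ that is Fredholm of index at most $0$ in its other variables. For a residual set of $g$, at every solution where the full linearization is onto, the linearization at fixed $g$ is also onto.

**Step 1: the Weyl tensor.** Algebraic Weyl tensors form a space of dimension greater than $n$. Put $N=n-1$. The Weyl tensors that are odd under reflection in a hyperplane $\nu^\perp$ are determined by the trace-free tensor $W(\cdot,\cdot,\cdot,\nu)$ on $\nu^\perp$. They form a space of dimension $N(N^2-4)/3$.

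Hence the Weyl tensors invariant under some reflection form a semialgebraic set of codimension at least $N(N^2-4)/3-N\ge2$. The map from 2-jets of metrics to Weyl tensors is a submersion. By Thom transversality, for a residual set of metrics $W$ vanishes nowhere, and the points where $W$ has a reflection symmetry contain no hypersurface. In particular, (B) is dense when $n\ge7$.

**Step 2: a nondegenerate positive solution.** Every metric of positive type has a positive solution of (Y) [12]. Suppose that the linearization of $(g,u)\mapsto L_gu-f(u)$ is not onto at such a solution. After a conformal change, $u=1$. A nonzero element $\varphi$ of the cokernel then satisfies
$$-\Delta\varphi=4n\varphi,\qquad\nabla^2\varphi=(\operatorname{Ric}-4ng)\varphi.$$

We argue as in [8]. The first equation shows that $\varphi$ changes sign. The second, restricted to geodesics, shows that $d\varphi\ne0$ on $\{\varphi=0\}$. It also shows that this hypersurface is totally geodesic. By the Codazzi equation, the curvature tensor there is invariant under reflection in the tangent hyperplane, and hence so is $W$.

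Step 1 excludes this for a residual set of metrics. Sard–Smale now shows that (A) is dense among metrics of positive type.

**Step 3: perturbing geodesics of $\hat g$.** Near a metric satisfying (A) or (B), the map $g\mapsto\hat g$ is smooth into the $H^{m-2}$ metrics. Fix $g$ in such a neighbourhood and a prime closed geodesic $\gamma$ of $\hat g$. A variation $h$ of $g$ induces a variation $\hat h$ of $\hat g$, and hence a variation $\mathsf f_h$ of the geodesic curvature vector of $\gamma$.

We claim that the fields $\mathsf f_h$ are dense among the $L^2$ normal fields along $\gamma$.

By conformal invariance assume $g=\hat g$. The field $\mathsf f_h$ depends only on the 1-jet of $\hat h$ along $\gamma$. If $\hat h$ vanishes on $\gamma$, then $\mathsf f_h=-\frac12\nabla^\perp\hat h_{tt}$. By approximation we may use variations of class $C^3$. Since $\gamma$ has only finitely many multiple points, it suffices to work in Fermi coordinates near short arcs that avoid them.

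In (A), let $a(t)$ be a smooth normal field supported in such an arc. Put
$$h=\psi\,(dt^2-s^{-1}|dw|^2),\qquad\psi=\chi(w/\rho)\,a(t)\cdot w.$$
The Euclidean expression $\operatorname{div}\operatorname{div}h-\Delta\operatorname{tr}h$ equals $(1+1/s)\partial_t^2\psi=O(\rho)$. By (1), the variation of $R_g$ is therefore also $O(\rho)$. Since $L_g-f'(1)$ is invertible, $\hat h-h=O(\rho)$ in $C^1$. Thus $\mathsf f_h\to-a/2$ as $\rho\to0$, which proves the claim.

In (B), let $a(t)$ be scalar and let $\nu\in\mathbb R^{n-1}$. Put $S_\nu=W(\cdot,\nu,\cdot,\nu)$ and
$$h=\chi(w/\rho)\,a(t)(\nu\cdot w)^3S_\nu.$$
Up to terms of order zero in $h$, the variation of $|W|$ is a nonzero constant times $W^{acbd}\nabla_c\nabla_dh_{ab}$. Hence $\mathsf f_h=c\,a(t)|S_\nu|^2\nu$ with $c\ne0$.

At each point, $S_\nu\ne0$ for some normal $\nu$. Otherwise all sectional curvatures of $W$ would vanish, because every 2-plane contains a nonzero normal vector. The vectors with $S_\nu\neq0$ form an open set, so they span the normal space. An $L^2$ field orthogonal to every $\mathsf f_h$ must therefore vanish. This proves the claim in (B).

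**Step 4: conclusion.** We follow the usual bumpy-metric argument, as in [17]. Cover the space of unparametrized immersed closed curves by countably many charts of $H^2$ normal graphs. In each chart, the geodesic equation for $\hat g$ is Fredholm of index $0$ in the curve.

At a prime geodesic, the full linearization has closed range, and this range is dense by Step 3. So it is onto. For a residual set of $g$, all prime closed geodesics of $\hat g$ are therefore nondegenerate.

Now add two unknowns $t_1\ne t_2$ and the equation $\gamma(t_1)=\gamma(t_2)$. The full linearization remains onto, because varying $\gamma$ and $t_1$ moves $\gamma(t_1)$ in any direction while fixing $\gamma(t_2)$. The index is now $2-n<0$. So for a residual set of $g$, all prime closed geodesics of $\hat g$ are embedded.

By the Lyusternik–Fet theorem, every closed Riemannian manifold has a closed geodesic, and hence a prime one. The hypotheses of Theorem 2 are thus dense, and Theorem 1 follows. ∎
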